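\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathscr A}\newcommand{\cK}{\mathscr K}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cm}{\mathfrak m}\newcommand{\cn}{\mathfrak n}
\newcommand{\ep}{\varepsilon}\newcommand{\un}{\mathrm{un}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\ord}{ord}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}

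\title[The nice dimensions in arbitrary characteristic]
{The nice dimensions, and the normal forms of general maps, in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the general maps of large degree from a smooth $n$-fold to $p$-space, over an
algebraically closed field of characteristic $\ell$. For $\ell=0$ they are stable, and have
finitely many normal forms, exactly in Mather's nice dimensions. We solve both problems for all
$n,p,\ell$. The two answers are no longer the same.
\begin{itemize}
\item We find the pairs $(n,p)$ for which general maps are stable. This is Mather's range for
$\ell\ge11$, and a smaller range for $\ell=2,3,5,7$.
\item We find the pairs for which general maps have finitely many normal forms. This is Mather's
range for $\ell\ge7$, Mather's range without the pair $(8,8)$ for $\ell=5$, and a much smaller
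range for $\ell=2,3$.
\item Between the two ranges a general map has finitely many unstable singularities. We give
their normal forms.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}\label{Sec.Results}
Take a generic map from an $n$-dimensional manifold to a $p$-dimensional one. The program of
Whitney and Thom, see \cite[\S2]{Ruas}, asks two questions. Is this map stable? Are its
singularities described by a finite list of normal forms? By the work of Mather, \cite{Mather4},
\cite{Mather5}, \cite{Mather6}, \cite{Mather.proj}, both answers are positive exactly in the
\emph{nice dimensions}. With $r:=p-n$, these are the pairs satisfying $p<M$, where
\[
\begin{array}{c|ccccc}
r& r\le-3& r=-2& r=-1& 0\le r\le 3& r\ge4\\ \hline
M& 7&6&8&7r+9&7r+8
\end{array}
\]

Much of the local theory is now available in positive characteristic. For contact equivalence see
e.g.\ \cite{GK}, \cite{BGM}, \cite{GPham}, \cite{PPG}. For left-right equivalence, Kerner,
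\cite{Kerner1}, \cite{Kerner2}, has extended the theory of unfoldings. He proved that stability is
equivalent to infinitesimal stability, and that stable germs are determined by their local algebras.

This leaves the two questions above open. Their classical solution uses Sard's theorem and the
separability of orbit maps, and both fail in characteristic $\ell>0$. The results known to us
treat particular classes of singularities.
\begin{itemize}
\item The case $p=1$ is the theory of Lefschetz pencils, \cite{Katz}.
\item Roberts, \cite{Roberts1}, \cite{Roberts2}, studied the corank one points of generic
projections, for $n\le p$. He proved that their loci behave as in characteristic zero, unless
$\ell$ divides the length of the local algebra, and he obtained normal forms.
\item Braune, \cite{Braune}, studied the smoothness of the first order Thom--Boardman loci and
the dimensions of the second order loci.
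\end{itemize}

We answer both questions in all dimensions and all characteristics. Put
\[
\rho:=\max(p-n,0),\qquad W:=\ell(\rho+1)-1,\qquad\text{and }W:=\infty\text{ if }\ell=0 .
\]
``General map'' means a general projection of a high Veronese embedding, or a general polynomial
map of large degree, see \S\ref{Sec.General}.

\medskip
\noindent{\bf A.} \emph{A general map is stable iff either $p<\min(M,W)$, or $\ell=2$, $p=1$ and
$n$ is even.} (Theorem \ref{Thm.Stable}.)

\smallskip
\noindent{\bf B.} \emph{The singularities of general maps have finitely many formal normal forms iff
$p<\min(M,2W)$.} (Theorem \ref{Thm.Finite}.)

\medskip
The number $W$ is the codimension, in the target, of the \emph{wild points}, the Morin points of
type $x^\ell$. Thus the only new obstruction to stability is one wild point. The only new
obstruction to finiteness is two wild points in one fibre. (If $\ell=2$ and $n-p$ is positive and
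odd, the cusp $x^2+y^3$ takes over both roles.) For example, the largest admissible $n$ is:
\[
\begin{array}{l|ccccc}
&\ell=2&\ell=3&\ell=5&\ell=7&\ell\ge11\text{ or }\ell=0\\ \hline
p=n,\text{ stability}&\text{none}&1&3&5&8\\
p=n,\text{ finiteness}&1&3&7&8&8\\
p=n+1,\text{ stability}&1&3&7&11&14\\
p=n+1,\text{ finiteness}&4&8&14&14&14
\end{array}
\]
The proofs do not use Mather's theorem, and they include the case $\ell=0$.

\subsection{The contents of the paper}
\begin{enumerate}[\S1]\setcounter{enumi}{1}
\item fixes the notation and recalls the standard local facts.
\item replaces the transversality theorem by a dimension count. A contact class of target
codimension $c\le p$ forces instability precisely when its Tjurina number $\tau$ exceeds $c$.
\item compares $\tau$ with $c$. Below the bound $\min(M,2W)$ there are finitely many contact
classes, and only the wild one has $\tau\ne c$.
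\item treats the unstable multigerms of general maps.
\begin{enumerate}[\S5.1]
\item gives the normal form of a general unstable multigerm with one wild point.
\item shows that two wild points have left-right moduli, within a single contact class.
\end{enumerate}
\item deduces the statements A and B.
\end{enumerate}

\section{Notations and conventions}
\subsection{Multigerms and groups}\label{Sec.Multigerms}
\begin{enumerate}[\bf i.]
\item The field $\kk$ is algebraically closed, of characteristic $\ell\ge0$. We fix $n,p\ge1$, take
$r,\rho,M,W$ as in \S\ref{Sec.Results}, and put $\nu:=\min(M,2W)$. The \emph{exceptional case} is:
$\ell=2$, and $n-p$ is positive and odd.

\item Let $R$ be the product of $s$ copies of $\kk[[x_1,\dots,x_n]]$, with Jacobson radical $\cm$.
Let $B:=\kk[[t_1,\dots,t_p]]$, with maximal ideal $\cn$. A \emph{multigerm} with $s$ branches is an
element $f\in\cm R^p$. It makes $R$ into a $B$-algebra. A \emph{germ} is a multigerm with $s=1$.
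It is \emph{critical} if $df$ is not onto at the origin. (For $n<p$ all the germs are critical.)

The left-right group is $\cA:=\Aut B\times\Aut R$. The contact group is
$\cK:=GL_p(R)\rtimes\Aut R$. Here $\Aut R$ acts on each branch separately, so the jets of both
groups are connected. Each $\cA$-orbit lies in a $\cK$-orbit.

\item Put $T_\cK f:=\Jac f+(f)R^p$, where $\Jac f:=\Der(R)f$. Put $T^1f:=R^p/T_\cK f$ and
$\tau(f):=\dim T^1f$. The constant vectors give a map $\kappa_f:\kk^p\to T^1f$.

We call $f$ \emph{stable} if $R^p=\Jac f+B\cdot\kk^p$. (For germs this is equivalent to the
triviality of all the unfoldings, \cite[\S6.1]{Kerner2}.) The $B$-module $R^p/\Jac f$ is
$\cn$-adically separated. By the complete Nakayama lemma, \emph{$f$ is stable iff $\kappa_f$ is onto.}

\item Let $A=\kk$ or $A=B$. Two surjections of $A[[x_1,\dots,x_n]]$ onto the same local $A$-algebra
differ by an automorphism. Two $p$-tuples that generate the same ideal of a local ring differ by an
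invertible matrix. In particular, the $\cK$-orbit of a germ is determined by its algebra $R/(f)$.
\end{enumerate}

\subsection{General maps}\label{Sec.General}
Let $X$ be a smooth irreducible locally closed $n$-dimensional subvariety of a projective space.
A map of degree $\delta$ is $f=(F_0:\dots:F_p)$, where the $F_j$ are forms of degree $\delta$. It
sends the complement in $X$ of their common zeros to $\mathbb P^p$. Alternatively, take $X$ in an
affine space, and the polynomial maps $X\to\mathbb A^p$ of degree $\le\delta$. Everything below
applies to both settings.

A \emph{general map} has a property if, for each $\delta\ge\delta_0$, the property holds on a dense
open set in the space of coefficients. The bound $\delta_0$ will depend only on $n,p,\kk$.

A \emph{singularity} of $f$ is its formal multigerm at the set of all the critical points of one
fibre. For a general map this set is finite, see Example \ref{Ex.at.most.p}. The map is called
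(locally) \emph{stable} if all its singularities are stable.

\subsection{Jets and codimensions}
The sets of multigerms used below are preimages of constructible sets in a jet space
$J^N:=\cm R^p/\cm^{N+1}R^p$. We identify them with these constructible sets, and put
\[
c(Z):=\codim Z+s\cdot r .
\]
This is the expected codimension of $Z$ in the target. Both $c$ and $\tau$ are additive over the
branches. The next two lemmas are standard, cf.\ \cite{BGM}, \cite{GPham}, \cite[\S5]{Kerner2}.

\begin{Lemma}\label{Lem.Determinacy}
Suppose $0<\tau:=\tau(f)<\infty$.
\begin{enumerate}[\bf 1.]
\item If $N\ge2\tau$ and $f'\equiv f$ modulo $\cm^{N+1}$, then $f'=U\phi(f)$ for some
$(U,\phi)\in\cK$ congruent to the identity modulo $\cm^{N+1-\tau}$.
\item $c(\cK f)\le\tau$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf 1.} One has $\cm^\tau R^p\subseteq T_\cK f$. If $f'-f\in\cm^jR^p$ with $j>2\tau$, write
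$f'-f=\xi(f)+Cf$, where the derivation $\xi$ and the matrix $C$ have coefficients in
$\cm^{j-\tau}$. Then $(1+C)f(x+\xi(x))\equiv f'$ modulo $\cm^{2(j-\tau)}\subseteq\cm^{j+1}$. Apply
the inverse transformation to $f'$ and iterate.

{\bf 2.} The tangent space to the orbit contains $\cm\Jac f+(f)R^p$. The codimension of this
subspace in $\cm R^p$ is at most $\tau+sn-sp$.
\end{proof}

\begin{Lemma}\label{Lem.Prenormal}
Let $E_1,\dots,E_\tau\in R^p$ give a basis of $T^1g$. Let $F\in R[[t]]^p$ satisfy $F\equiv g$
modulo $\cn$. A $B$-automorphism of $R[[t]]$ and an invertible matrix, both trivial modulo $\cn$,
take $F$ to
\begin{equation}\label{Eq.Prenormal}
g+\textstyle\sum a_jE_j,\qquad a_j\in\cn .
\end{equation}
The class of $F-g$ in $\cn/\cn^2\otimes T^1g$ is unchanged. One can arrange that each Taylor
coefficient of $a_j$ is a polynomial in finitely many coefficients of $F$, and that $F$ is
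unchanged if it already has this form.
\end{Lemma}
\begin{proof}
Choose a continuous linear section of the surjection $(\xi,C,\alpha)\mapsto\xi(g)+Cg+\sum\alpha_jE_j$
onto $R^p$, with $\xi=0$ and $C=0$ on the span of the $E_j$. Suppose $F$ has the form
\eqref{Eq.Prenormal} modulo $\cn^i$. Decompose its terms of $t$-degree $i$ by this section, and
apply $x\mapsto x-\xi(x)$ and $1-C$. This gives the form \eqref{Eq.Prenormal} modulo $\cn^{i+1}$.
\end{proof}

The $B$-algebra of a multigerm $f$ is $R[[t]]/(f-t)$. Thus each $f\in\cK g$ can be defined by
equations \eqref{Eq.Prenormal}, and the linear part of $(a_j)$ is identified with $-\kappa_f$. So $f$ is
stable iff $a_1,\dots,a_\tau$ are part of a coordinate system of $B$. This gives the result of
\cite{Mather4}, \cite[\S6.3]{Kerner2}, in the form we need.

\begin{Corollary}\label{Cor.Stable.Unique}
$\cK$-equivalent stable multigerms are $\cA$-equivalent.
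\end{Corollary}

\subsection{Residual parts and Morin germs}\label{Sec.Morin}
\begin{enumerate}[\bf i.]
\item The germs with $\dim\coker df=b$ form a set with $c=b(b-r)+r$. Each of them is
$\cK$-equivalent to $(u,g)$. Here $u$ consists of $p-b$ coordinates, and $g$ consists of $b$ series
of order $\ge2$ in the other $b-r$ coordinates.

\item By $q(w)$ we denote a quadratic form with non-degenerate Hessian, namely $\sum w_i^2$ for
$\ell\ne2$, and $w_1w_2+w_3w_4+\cdots$ for $\ell=2$. A unit factor in front of $q$ can be absorbed
into $w$. The splitting lemma holds for every $\ell$, \cite{GPfister}: a series in $(x,w)^2$ whose
Hessian in $w$ is non-degenerate is right equivalent to $\psi(x)+q(w)$.

In both reductions, adding higher order terms in the residual variables to the germ adds them to
$g$, resp.\ $\psi$. Hence the codimension of a further condition can be computed on $g$, resp.\ $\psi$.

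\item Outside the exceptional case the \emph{Morin germ} $A_{d-1}$ is
\[
\big(u,\ x^d+q(w),\ 0,\dots,0\big),
\]
with $\min(n,p)-1$ variables $u$, with $\max(n-p,0)$ variables $w$, and with $\rho$ zeros. It has
$\tau=d(\rho+1)-1$ if $\ell\nmid d$, and $\tau=d(\rho+1)$ if $\ell\mid d$. By i.\ and ii.\ the orbit
of a critical Morin germ has $c=d(\rho+1)-1$. (For $\ell=2$ and $n>p$ we claim, and use, this only
for $d=2$.) The orbit of $A_{\ell-1}$ is called \emph{wild}. It has
\begin{equation}\label{Eq.Wild}
c=W,\qquad \tau=W+1 .
\end{equation}
In the exceptional case, and for $\ell=0$, there is no wild orbit.
\end{enumerate}

\section{The jets of general maps}
\subsection{Which jets occur}
\begin{Lemma}\label{Lem.Occur}
Let $Z\subseteq J^N$ be constructible and $\cA$-invariant.
\begin{enumerate}[\bf 1.]
\item A general map has no multigerms in $Z$ if $c(Z)>p$, and at most finitely many if $c(Z)=p$.
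\item Suppose $c(Z)\le p$. If $s>1$, suppose also that all the branches of all the members of $Z$
satisfy $0<\tau<\infty$. Then a general map has a multigerm in $Z$.
\end{enumerate}
In both parts one can take $\delta_0=2s(N+1)$.
\end{Lemma}
\begin{proof}
We can assume $Z$ is irreducible and locally closed. Let $P$ be the space of coefficients. Let
$\Xi$ consist of the pairs $(f,S)$, where $S$ is an $s$-tuple of distinct points of $X$, the map $f$
sends $S$ to one point, and its jet at $S$ lies in $Z$.

Polynomials of degree $\delta$ have arbitrary $N$-jets at any $2s$ distinct points. So the
evaluation map from the pairs $(f,S)$ to the bundle of multijets is smooth and surjective, with
irreducible fibres. Therefore $\Xi$ is irreducible, and
\[
\dim\Xi=\dim P+sn-(s-1)p-\codim Z=\dim P+p-c(Z).
\]
This proves part 1.

For part 2 fix $(f_0,S_0)\in\Xi$. Let $P_0\subset P$ be the affine space of the tuples of polynomials
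having the same $N$-jets at $S_0$ as those of $f_0$. Their jets at any $S$ disjoint from $S_0$ are
still arbitrary. By the same count, for general $f\in P_0$ the tuples $S\in\Xi_f$ disjoint from
$S_0$ form a set of dimension $\le p-c(Z)$.

Only finitely many $S\in\Xi_f$ meet $S_0$. For $s=1$ this is clear. For $s>1$ such a tuple consists
of isolated points of the set of critical points in the fibre $f^{-1}f(S_0)$. Thus $\Xi\to P$ has a
non-empty fibre of dimension $\le\dim\Xi-\dim P$. Hence it is dominant.
\end{proof}

\begin{Example}\label{Ex.at.most.p}
The set of critical germs has $c\ge1$. Therefore a fibre of a general map contains at most $p$
critical points.
\end{Example}

\subsection{The unstable part of a contact class}
Denote by $Z^\un$ the set of unstable members of $Z$. For $0<\tau(f)<\infty$ and $N\ge2\tau(f)$ put
\[
G:=GL_p(R/\cm^{N+1}),\qquad \Omega_f:=\{U\in G\mid U^{-1}f\text{ is unstable}\}.
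\]
Multiplication by $U$ identifies $T^1(U^{-1}f)$ with $T^1f$. It turns $\kappa_{U^{-1}f}$ into the
map $\kappa^U:\kk^p\to T^1f$ given by the columns of $U$.

\begin{Lemma}\label{Lem.Unstable}
Let $Z$ be a $\cK$-invariant set on which $\tau$ is constant, $0<\tau<\infty$.
\begin{enumerate}[\bf 1.]
\item $c(Z^\un)\ge c(Z)+\max(p-\tau+1,0)$, with equality if $\cm T^1f\ne0$ for all $f\in Z$.
\item If $f\in Z$ and $\cm T^1f\ne0$, then $\Omega_f$ and $(\cK f)^\un$ are irreducible. Moreover, the
maps $\kappa^U$, $U\in\Omega_f$, are dense among the non-surjective maps $\kk^p\to T^1f$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The non-surjective maps form an irreducible variety $\Delta\subseteq\Hom(\kk^p,T^1f)$, of
codimension $\max(p-\tau+1,0)$. The map $U\mapsto\kappa^U$ is the restriction to the open set $G$ of
a linear surjection from the space of all matrices. Hence $\Omega_f$ is either empty, or
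irreducible of the same codimension and dominant over $\Delta$.

If $\cm T^1f\ne0$, take a hyperplane of $T^1f$ that does not contain $\cm T^1f$. Add elements of
$\cm R^p$ to the columns of the unit matrix so as to move them into this hyperplane. This gives a
point of $\Omega_f$. The set $(\cK f)^\un$ is the image of $\Aut R\times\Omega_f$ under
$(\phi,U)\mapsto\phi(U^{-1}f)$. This proves part 2.

The set $\{(U,f)\in G\times Z\mid U\in\Omega_f\}$ is isomorphic to $G\times Z^\un$. Computing its
dimension by the projection to $Z$ gives part 1.
\end{proof}

\section{Contact orbits of small codimension}
In this section $s=1$.

\begin{Theorem}\label{Thm.Orbits}
The set of critical germs is the union of a set with $c\ge\nu$ and of finitely many $\cK$-orbits
with $c<\nu$. Each of these orbits has $\tau=c$, unless it is the wild orbit. Outside the
exceptional case, those with $c<3\rho+4$ are Morin orbits.
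\end{Theorem}

For the first two assertions it is enough to cover the critical germs by the wild orbit and
finitely many sets $Z$, each satisfying
\begin{equation}\label{Eq.Cover}
c(Z)\ge\nu\qquad\text{or}\qquad \tau\le c(Z)\text{ on }Z .
\end{equation}
Indeed, for $j\le\nu$ the non-wild critical germs with $\tau\ge j$ then form a set with $c\ge j$.
By Lemma \ref{Lem.Determinacy}, an orbit with $\tau=j$ has $c\le j$. So it has $c=j$ and is dense in
a component of this set.

We construct the covers in \S\ref{Sec.n.le.p} and \S\ref{Sec.n.gt.p}. The orbits that appear are
known in characteristic zero, \cite{Mather6}, \cite{Arnold}, \cite{Giusti}. For related lists and
dimension counts in positive characteristic see \cite{GK}, \cite{Poonen}, \cite{CEVV}, \cite{PPG}.
We have to compare $\tau$ with $c$ at every prime, so we give the computations.

We quote one classical fact, see e.g.\ \cite{AEI}. For $\ell\ne2,3$ the pencils of ternary quadrics
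form finitely many orbits. Those of codimension $\le2$ are
\begin{equation}\label{Eq.Pencils}
\langle xy,\,z^2+x^2+y^2\rangle,\qquad\langle xy,\,z^2+x^2\rangle,\qquad
\langle xy,\,z^2\rangle,\qquad\langle x^2+yz,\,xy\rangle,
\end{equation}
of codimensions $0,1,2,2$.

\subsection{Some Artinian algebras}
Let $Q$ be a local algebra of length $d$ and embedding dimension $e$. Its maximal ideal is also
denoted by $\cm$. Call $Q$ \emph{good} if $\dim\Der Q=\dim\Aut Q$.

Suppose $Q$ comes from an algebra that is finite and free over $\mathbb Z$. By semicontinuity,
$\dim\Aut Q$ is at least its value in characteristic zero, and there it equals $\dim\Der Q$. So
\emph{$Q$ is good if $\dim\Der Q$ is the same as in characteristic zero.}

\begin{Lemma}\label{Lem.Algebras}
\begin{enumerate}[\bf 1.]
\item A quotient of $\kk[[x,y]]/(xy)$ with $e=2$ has $\dim\Aut Q\ge d$. There are finitely many of
each length. They are good if $d<2\ell$ or $\ell=0$.
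\item Let $\ell\ne2$. The algebras with $e\ge2$ and $\dim\cm^2/\cm^3=1$ are good. There are finitely
many of each length, and $\dim\Aut Q\ge d+e-2+\binom{e-1}2$.
\item Let $\ell\ne2$. The algebras with $\cm^2=0$ are good, and so is $\kk[[x,y]]/(x^2,xy^2,y^3)$.
\item Let $\ell\ne2,3$. The quotients of $\kk[[x,y]]$ by the following ideals are good:
\[
(x,y)^3,\quad(x^2,y^3),\quad(x^2,xy^2,y^4),\quad(x^2+y^3,xy^2,y^4),\quad(x^2+y^3,xy^2).
\]
The last algebra, denoted by $Q'$, has length $7$, and $\dim\Der Q'=8$.
\item Let $\ell\ne2,3$. There are finitely many algebras with Hilbert function $(1,3,2)$, all good.
\item Let $\ell\ne2$. The algebra $Q'':=\kk[[x,y,z]]/(xy,xz,yz,x^3+y^2+z^2)$ has Hilbert function
$(1,3,2,1)$, and $\dim\Der Q''=8$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For a derivation $\xi$ write $\xi_x:=\xi(x)$, and so on.

{\bf 1.} Let $a,b\ge2$ be the orders of the ideal on the two axes. The ideal lies between
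$(x^{a+1},y^{b+1})$ and $(x^a,y^b)$. After a scaling it is $(x^a,y^b)$, with $d=a+b-1$, or
$(x^a+y^b)$, with $d=a+b$. The map $Q^2\to\cm$, $(\xi_x,\xi_y)\mapsto y\xi_x+x\xi_y$, is onto. Its
kernel has dimension $d+1$ and lies in $\cm\oplus\cm$. For $(x^a,y^b)$ there are no further
conditions. For $(x^a+y^b)$ there is the condition $ax^{a-1}\xi_x+by^{b-1}\xi_y=0$, with values in
the one-dimensional socle. It is non-trivial on $(x,0)$ or on $(0,y)$, unless $\ell$ divides both
$a$ and $b$.

{\bf 2.} These are the stretched algebras of \cite{Sally}. Choose $x$ with $\cm^2=(x^2)$, and modify
the other generators $y_1,\dots,y_{e-1}$ to get $xy_i=0$. Put $\sigma:=d-e$. Then $x^{\sigma+1}=0$
and $y_iy_j=S_{ij}x^\sigma$. The symmetric matrix $S$ can be made diagonal, with entries $0,1$. Write
\[
\xi_x=\varphi(x)+\textstyle\sum\beta_jy_j,\qquad \xi_{y_i}=\psi_i(x)+\sum A_{ij}y_j .
\]
The relations $xy_i=0$ give $\varphi(0)=\psi_i(0)=0$ and $x\psi_i=-(S\beta)_ix^\sigma$. This leaves
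one parameter in each $\psi_i$. The remaining condition is $AS+SA^T=\sigma\varphi'(0)S$, and it has
a scalar solution $A$. Hence
\[
\dim\Der Q=\sigma+2(e-1)+\dim\{A\mid AS+SA^T=0\}.
\]
The last term does not depend on $\ell\ne2$, and is at least $\binom{e-1}2$.

{\bf 3, 4.} For a monomial ideal the derivations are spanned by monomial ones,
$x^\alpha\partial_i$. Whether $x^\alpha\partial_i$ preserves the ideal does not depend on $\ell$, as
long as no generator has an exponent that is a positive multiple of $\ell$. This covers all the
listed monomial ideals, except for $(x^2,xy^2,y^3)$ with $\ell=3$. There only the derivations
$x^j\partial_y$ are in question. They preserve the ideal iff $j\ge1$, as in characteristic zero.

Give $x,y$ the weights $3,2$. Then $Q'$ has the basis $1,y,x,y^2,xy,y^3,y^4$, of weights
$0,2,3,4,5,6,8$. The derivations form the kernel of
\[
(\xi_x,\xi_y)\mapsto(2x\xi_x+3y^2\xi_y,\ y^2\xi_x+2xy\xi_y).
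\]
This map has rank one when $\xi$ has weight $-3,-2,\dots,2$, and vanishes in the other weights. So
the kernel has dimension $14-6=8$. For $Q'/(y^4)$ the conditions have rank one in the weights
$-3,\dots,0$ only, and the dimension is $12-4=8$.

{\bf 5.} Here $Q=\kk\oplus V\oplus S^2V/L$, and $L^\perp$ is a pencil of quadrics. This gives the
finiteness. If $x\in\cm$ and $\xi_x$ were a unit, then differentiating $x^3=0$ would give $x^2=0$,
and then $x=0$. So derivations preserve $\cm$, and $\Der Q=\Hom(V,\cm^2)\oplus\mathfrak g$, where
$\mathfrak g\subset\mathfrak{gl}(V)$ is the stabilizer of $L$. The first summand integrates to
automorphisms. The algebra $\mathfrak g$ contains the Jordan parts of its elements, so it remains
to integrate nilpotent and semisimple elements $A\in\mathfrak g$.
\begin{itemize}
\item If $A$ is nilpotent, then $\exp(\ep A)$ acts on $S^2V$ as $\sum_{i\le4}\ep^iA^i/i!$. Thus it
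preserves $L$.
\item If $A$ is diagonal, let $H\subset\mathbb Z^3$ be spanned by the differences of the exponents of
quadratic monomials with equal $A$-eigenvalues. Up to sign and order, these differences are
$(1,-1,0)$, $(2,-2,0)$, $(2,-1,-1)$. Their $2\times2$ minors are at most $4$ in absolute value. So
$\mathbb Z^3/H$ has no $\ell$-torsion, and the diagonal group with this character group is smooth.
Its Lie algebra contains $A$. It acts by scalars on the eigenspaces of $A$ in $S^2V$, hence it
preserves $L$.
\end{itemize}

{\bf 6.} A basis is $1,x,y,z,x^2,y^2,z^2$, and the socle is $\langle y^2,z^2\rangle$. The three
monomial relations say that, modulo the socle, $\xi_x=\alpha x+\alpha'x^2$, $\xi_y=\beta y$ and
$\xi_z=\beta'z$. The last relation gives $2\beta=2\beta'=3\alpha$. So the dimension is $2+6$.
\end{proof}

\subsection{The case $n\le p$}\label{Sec.n.le.p}
If the algebra $Q=R/(f)$ has length $d$, then the exact sequence
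$0\to\Der Q\to Q^n\to Q^p\to T^1f\to0$ gives
\begin{equation}\label{Eq.tau}
\tau(f)=rd+\dim\Der Q .
\end{equation}
Let $\cQ$ be a class of algebras of length $d$ and embedding dimension $e$. Let $h$ be the dimension
of the set of ideals of $\kk[[x_1,\dots,x_e]]$ that define them. Put $\gamma(\cQ):=e(d-1)-h$. For a
single algebra $\gamma=\dim\Aut Q$. Indeed, the surjections onto $Q$ form an open subset of
$\cm^{\oplus e}$, and those with a given kernel form a free $\Aut Q$-orbit.

The ideals of $R$ with quotient in $\cQ$ depend on at most $h+(n-e)(d-1)$ parameters. Lying in one
of them imposes $p(d-1)$ conditions on the components of $f$. Therefore:
\begin{equation}\label{Eq.c}
\text{the germs whose algebra has a quotient in $\cQ$ form a set with }\ c\ge rd+\gamma(\cQ).
\end{equation}
This includes the germs of infinite length. We record three consequences.
\begin{enumerate}[(a)]
\item The orbit with a good algebra satisfies \eqref{Eq.Cover}, by \eqref{Eq.tau}.
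\item A quotient of length $7$ in a class with $\gamma\ge9$ forces $c\ge M$. For $r\ge4$ it is enough
to have $\gamma\ge8$.
\item Suppose $d=7$, $\dim\Aut Q=8$, and the ideal of $Q$ in $R$ can be generated by $p$ elements.
Failing to generate this ideal is a proper closed condition on a $p$-tuple of its elements. So the
germs having $Q$ as a \emph{proper} quotient have $c\ge7r+9\ge M$.
\end{enumerate}
The germs of embedding dimension $e$ have $c=e(e+r)+r$. For $e\le1$ they are Morin germs, up to a set
with $c\ge\nu$. If $c<2W$ then $d<2\ell$, so $\tau=c$ unless $d=\ell$. For $e\ge2$ one has
$c\ge3r+4$, which is the last assertion of the theorem. It remains to cover the germs with $e\ge2$.

\medskip
\noindent{\bf The case $\ell\ne2,3$ and $e=2$.} Let $I\subset\kk[[x,y]]$ be the ideal, and let $I_2$
be its space of quadratic parts.
\begin{itemize}
\item Suppose $I_2$ contains a non-degenerate form. Then we can assume $xy\in I$. By Lemma
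\ref{Lem.Algebras}.1 and \eqref{Eq.c}, length $\ge d$ forces $c\ge d(r+1)$. So, up to a set with
$c\ge\nu$, we get finitely many good algebras.

\item Suppose $I_2=0$. Then either $I=(x,y)^3$, or there is a quotient with Hilbert function
$(1,2,3,1)$. This class has $h=3$ and $\gamma=9$.

\item Otherwise $I_2=\langle x^2\rangle$. In length $5$ we get $(x^2,xy^2,y^3)$. In length $6$ we get
$I=(x^2+C_1,C_2)+(x,y)^4$, with cubics $C_i\in\langle xy^2,y^3\rangle$ and $C_2\ne0$. If $C_2$
involves $y^3$, complete the cube and then the square, to get $(x^2,y^3)$. If not, we get
$(x^2+\alpha y^3,xy^2,y^4)$, with $\alpha\in\{0,1\}$. All these algebras are good.

In length $\ge7$ there is a quotient with Hilbert function $(1,2,2,2)$ or $(1,2,2,1,1)$. In the
first case its ideal is $(x^2+C_1)+(x,y)^4$. Counting the choice of the line $\langle x\rangle$, we
get $h\le3$. In the second case the cubic initial form is divisible by $x$, and the ideal is
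\[
(x^2+\alpha y^3+\alpha'y^4,\ xy^2+\beta y^4)+(x,y)^5 .
\]
For $\alpha=0$ again $h\le3$. Both classes have $\gamma\ge9$, and (b) applies. For $\alpha\ne0$
replace $x$ by $x+\beta y^2$ and multiply it by a suitable unit. This gives $Q'$, a complete
intersection. Apply (a) and (c).
\end{itemize}

\noindent{\bf The case $\ell\ne2,3$ and $e=3$.} Here $c\ge4r+9$, so we can assume $r\ge1$. The
algebras of length $\le6$ are covered by parts 2, 3, 5 of Lemma \ref{Lem.Algebras}. The others have
a quotient with one of the following Hilbert functions.
\begin{itemize}
\item $(1,3,1,1,1)$. Then $\gamma\ge9$, by Lemma \ref{Lem.Algebras}.2.
\item $(1,3,3)$. Then $h=\dim\Gr(3,6)=9$ and $\gamma=9$.
\item $(1,3,2,1)$. Let $V$ be the space of linear forms. The ideal is determined by its initial
forms $I_2\subset S^2V$ and $I_3\subset S^3V$, and by a linear map $I_2\to S^3V/I_3$. The latter
gives $4$ parameters. The hyperplane $I_3$ is the kernel of a symmetric trilinear form $T$. The
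forms $T(v,\cdot,\cdot)$ lie in the plane $I_2^\perp$. So the quotient of $V$ by the radical of $T$
has dimension $2$ or $1$.

In the first case $I_3$ depends on $2+3$ parameters and determines $I_2$. Thus $h\le9$. In the
second case $I_3$ depends on $2$ parameters, and $I_2$ on $4$ more. We get an irreducible family of
dimension $10$. It contains the ideals defining $Q''$, and by Lemma \ref{Lem.Algebras}.6 these form
a set of dimension $\ge18-8$. Hence $Q''$ is good, and the other algebras of the family have $h\le9$.

The classes with $h\le9$ have $\gamma\ge9$. The ideal of $Q''$ in $R$ has $n+1\le p$ generators, so
(a) and (c) apply.
\end{itemize}

\noindent{\bf The case $\ell\ne2,3$ and $e\ge4$.} Here $c\ge5r+16$, so we can assume $r\ge4$. The
algebras of length $\le6$ are covered by parts 2, 3 of Lemma \ref{Lem.Algebras}. The others have a
quotient with Hilbert function $(1,4,2)$, $(1,4,1,1)$, $(1,5,1)$ or $(1,6)$. The first class has
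$\gamma=24-16=8$. The others have $\gamma\ge12$. Apply (b).

\medskip
\noindent{\bf The case $\ell=3$.} Now $\nu=6r+4$. The algebras with $e\ge2$ and $d\le5$ are covered by
parts 1--3 of Lemma \ref{Lem.Algebras}. All the classes of length $6$ with $e\ge2$ have $\gamma\ge6$.
For the algebras of parts 1, 2 this is stated in the lemma. The remaining Hilbert functions are
$(1,2,2,1)$ with $I_2=\langle x^2\rangle$, $(1,2,3)$, $(1,3,2)$ and $(1,5)$. They have $h\le3,0,8,0$,
respectively. So length $\ge6$ forces $c\ge\nu$.

\medskip
\noindent{\bf The case $\ell=2$.} Now $\nu=4r+2$. The only algebra with $e\ge2$ and $d\le3$ is
$\kk[[x,y]]/(x,y)^2$. It is good by Lemma \ref{Lem.Algebras}.1. The classes $(1,2,1)$ and $(1,3)$
have $\gamma=4$ and $\gamma=9$. So length $\ge4$ forces $c\ge\nu$.

\subsection{The case $n>p$}\label{Sec.n.gt.p}
Use the notation of \S\ref{Sec.Morin}. The germs with $b=1$ have $c=1$. Those with $b=2$ have
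$c=4-r$, and those with $b\ge3$ have $c\ge11$. Thus we need only $b=1$, and also $b=2$ if $r=-1$
and $\ell\ne2,3$.

If $\ell=2$ then $\nu=2$, and only the general germ with $b=1$ matters. In the exceptional case its
Hessian is non-degenerate, so $\tau=1$. Otherwise it splits as $(\text{unit})\cdot x^2+q(w)$, and is wild.

From now on $\ell\ne2$. Adding terms of higher weight to a weighted homogeneous germ does not
increase $\tau$, by semicontinuity. So it is enough to bound $\tau$ for the principal parts.

\medskip
\noindent{\bf The case $b=1$.} The germs with Hessian of corank $e$ have $c=1+\binom{e+1}2$. For
$e\le1$ we get the Morin germs, as before. For $e\ge2$ one has $c\ge4$. This proves the last
assertion of the theorem, and finishes the case $\ell=3$, where $\nu=4$. If $e\ge3$ then $r\le-2$
and $c\ge7\ge M$. Let $e=2$ and $\ell\ne2,3$, and consider the cubic part of $\psi(x,y)$.
\begin{itemize}
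\item It has a simple factor. Then $\psi$ is right equivalent to $x^2y+\varphi(y)$, with
$\ord\varphi\ge3$. For $\ord\varphi=j-1$ the space $T^1$ has the basis $1,x,y,\dots,y^{j-2}$, so
$\tau=j$. All the germs with larger $\ord\varphi$ lie in the boundary of this class. By induction,
$\ord\varphi\ge j-1$ forces $c\ge j$.
\item It is $x^3$, and $c=6$. The general principal part is $x^3+y^4$, with $\tau=6$. If $y^4$ is
absent then $c=7$, and the general principal part is $x^3+xy^3$, with $\tau=7$. The rest has $c\ge8$.
\item It vanishes. Then $c=8$.
\end{itemize}

\noindent{\bf The case $b=2$, $r=-1$.} Here $g=(g_1,g_2)$ depends on $x,y,z$, and $c=5$. Linear
dependence of the quadratic parts has codimension $5$. Thus, up to a set with $c\ge8$, the quadratic
parts are as in \eqref{Eq.Pencils}. Removing another set with $c\ge8$, we get:
\[
\begin{array}{l|c|c|l}
\text{quadratic parts}&c&\text{weights of }x,y,z&\text{principal part}\\ \hline
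(xy,\ z^2+x^2+y^2)&5&1,1,1&(xy,\ z^2+x^2+y^2)\\
(xy,\ z^2+x^2),\ \text{with }y^3\text{ in }g_2&6&3,2,3&(xy,\ z^2+x^2+y^3)\\
(xy,\ z^2+x^2),\ \text{without }y^3\text{ in }g_2&7&2,1,2&(xy,\ z^2+x^2+y^4)\\
(xy,\ z^2)&7&2,2,3&(xy,\ z^2+x^3+y^3)\\
(x^2+yz,\ xy)&7&4,5,3&(x^2+yz,\ xy+z^3)
\end{array}
\]
In the third line $x$ and $z$ have been shifted by multiples of $y^2$. In the third and fourth
lines a multiple of $g_1$ has been subtracted from $g_2$. The removed set is given by the vanishing
of the resulting coefficient of $y^4$, resp.\ of $x^3$ or $y^3$, resp.\ of $z^3$.

Let $E_1,E_2$ be the unit vectors. For $(xy,z^2+x^i+y^j)$, with $2\le i,j\le4$, the Jacobian
relations in $T^1$ are $yE_1=-ix^{i-1}E_2$, $xE_1=-jy^{j-1}E_2$ and $zE_2=0$. They give
$x^iE_2=y^jE_2=0$. So $T^1$ is spanned by $E_1$, $zE_1$ and
$\{1,x,\dots,x^{i-1},y,\dots,y^{j-1}\}E_2$. Thus $\tau\le i+j+1=c$.

In the last line the Jacobian relations are $2xE_1=-yE_2$, $zE_1=-xE_2$ and $yE_1=-3z^2E_2$. The vector
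$E_2$ is killed by $g_1,g_2$ and by the Jacobian minors. Hence it is killed by $x^2,yz,xy,z^3$ and
$y^2-6xz^2$. The relation $g_2E_1=0$ gives $(y^2+2xz^2)E_2=0$. So $T^1$ is spanned by $E_1$ and
$\{1,x,y,z,xz,z^2\}E_2$. Thus $\tau\le7$.

This completes the proof of Theorem \ref{Thm.Orbits}. \qed

\subsection{The first contact moduli}
The following families are those of Thom and Mather, \cite{Mather6}.

\begin{Lemma}\label{Lem.Moduli}
Suppose $\ell\ne2$ and $p\ge M$. There is an irreducible $\cK$-invariant set $Z\subset J^4$ of
critical germs, with $c(Z)=M$ and $\dim\coker df\le\rho+4$, in which no $\cK$-orbit is dense.
\end{Lemma}
\begin{proof}
Define $Z$ by the table.
\[
\begin{array}{c|l|l|l}
r&\text{condition}&c(Z)&\text{invariant}\\ \hline
r\ge4&b=r+4,\ j^2g\text{ spans }8\text{ quadrics}&(5r+16)+2(r-4)&\Gr(8,10)/PGL_4\\
0\le r\le3&b=r+3,\ j^2g\text{ spans }3\text{ quadrics}&(4r+9)+3r&\Gr(3,6)/PGL_3\\
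r=-1&b=1,\ \ord g=4&1+3+4&\mathbb P^4/PGL_2\\
r=-2&b=2,\ j^2g\text{ spans }2\text{ quadrics}&6&\Gr(2,10)/PGL_4\\
r\le-3&b=1,\ \text{corank }3,\ \ord\psi=3&1+6&\mathbb P^9/PGL_3
\end{array}
\]
The span of the initial forms of $g$, resp.\ $\psi$, is a $\cK$-invariant up to a linear change of
variables. In each line the space of these spans has dimension one more than the group.
\end{proof}

\section{Multigerms with wild points}
In this section $\ell>0$.

\subsection{One wild point: the normal form}\label{Sec.One.Wild}
Suppose we are not in the exceptional case. Let $\cO$ be the $\cK$-orbit of a multigerm $g$ with
critical Morin branches $A_{d_1-1},\dots,A_{d_s-1}$, where
\[
d_1=\ell,\qquad d_i<\ell\ \text{ for }i>1,\qquad c:=c(\cO)\le p .
\]
Thus $\tau=c+1$. Put $m:=p-c$. Apply Lemma \ref{Lem.Prenormal} to the monomial basis of $T^1g$, and
eliminate the variables $u$. The $i$'th branch of any $f\in\cO$ is then defined, as a quotient of
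$B[[x,w]]$, by the equations
\begin{equation}\label{Eq.System}
P_i+q(w)=G_{i1}=\dots=G_{i\rho}=0,\qquad
P_i=x^{d_i}+\sum_ja_{ij}x^j,\qquad G_{ik}=\sum_{j<d_i}b_{ikj}x^j .
\end{equation}
In $P_1$ the sum is over $0\le j\le\ell-1$. For $i>1$ it is over $0\le j\le d_i-2$. All the
coefficients lie in $\cn$. We call such a collection of equations a \emph{system}. Denote by $v$
the tuple of its $c$ coefficients other than $a_{10}$. Put
\[
\lambda(v):=a_{1,\ell-1}+\sum_{i>1}\big(a_{i,d_i-2}+b_{i,1,d_i-1}\big),\qquad
\theta(z_1,\dots,z_m):=z_1z_2+z_3z_4+\cdots .
\]
In $\lambda$ we omit the coefficients that do not exist (for $d_i=1$ or $\rho=0$). For odd $m$ the
last term of $\theta$ is $z_m^2$ if $\ell\ne2$, and $z_m^3$ if $\ell=2$.

\begin{Definition}\label{Def.Model}
The \emph{model} is the system in which $(v,z_1,\dots,z_m)$ are coordinates of $B$, and
\[
a_{10}=\lambda(v)+\theta(z).
\]
\end{Definition}
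On each branch its equations have independent linear parts. So the model defines a multigerm
$f_*\in\cO^\un$.

\begin{Theorem}\label{Thm.Wild.Normal.Form}
The set $\cO^\un$ is irreducible, and $c(\cO^\un)=p$. All the multigerms in a dense open subset of
$\cO^\un$ are $\cA$-equivalent to $f_*$.
\end{Theorem}
\begin{proof}
The first sentence follows from Lemma \ref{Lem.Unstable}. Write $\mathbf a:=(a_{10},v)$, and define
the linear form $\Lambda(\mathbf a):=a_{10}-\lambda(v)$.

\smallskip
\noindent{\bf Step 1.} (The moves.) For $\ep\in B$ and $j\ge0$ consider the following moves on the
$i$'th branch. We assume $\ep(0)\ne-1$.
\begin{enumerate}[(I)]
\item Substitute $x(1+\ep x^j)$ for $x$, and divide the first equation by $(1+\ep x^j)^{d_i}$.
\item Add $\ep x^jG_{ik}$ to $P_i$.
\item Add $\ep x^jG_{ik}$ to $G_{i1}$.
\end{enumerate}
After a move we restore the shape \eqref{Eq.System}. Namely, apply the Weierstra\ss\ preparation to
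$P_i$, absorbing the units into $q(w)$. For $i>1$ shift $x$ to remove the term $x^{d_i-1}$. Then
reduce each $G_{ik}$ modulo $P_i$. (The variables $w$ and the equations $G_{ik}$ are never both
present.) The $B$-algebra does not change.

To each move corresponds a linear operator $D$ on the coefficients. For (I) it acts by
$x^a\mapsto(a-d_i)x^{a+j}$ on $P_i-x^{d_i}$, and by $x^a\mapsto ax^{a+j}$ on $G_{ik}$. For (II) and
(III) it puts $x^jG_{ik}$ in the place of $P_i$, resp.\ $G_{i1}$, and zero elsewhere. In all cases the
monomials not allowed in \eqref{Eq.System} are dropped. By direct expansion one gets:
\begin{itemize}
\item If $\ep\in\cn^{N-1}$ with $N\ge2$, then the new coefficients are
$\mathbf a'\equiv\mathbf a+\ep D\mathbf a$ modulo $\cn^{N+1}$.
\item If $\ep\in\kk$, then $\mathbf a'\equiv L(\ep)\mathbf a$ modulo $\cn^2$. Here $L(\ep)$ is an
invertible matrix, rational in $\ep$, with $L(0)=1$ and $L'(0)=D$.
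\end{itemize}

Modulo the ideal $(v)$ one has $G_{ik}=0$, $P_1=x^\ell+a_{10}$, and $P_i=x^{d_i}$ for $i>1$. Only
the move (I) on the first branch changes this. It replaces $P_1$ by
$x^\ell+a_{10}(1+\ep^\ell x^{j\ell})^{-1}$, which is again a series in $x^\ell$. Therefore every move satisfies
\begin{equation}\label{Eq.mod.v}
(v')\subseteq(v),\qquad a'_{10}\equiv a_{10}\ \text{ modulo }\ (v)+(\ep^\ell a_{10}).
\end{equation}
For $\ep\in\kk$ it also gives $a'_{10}\equiv\sigma a_{10}$ modulo $(v)+(a_{10}^2)$, with
$\sigma\in\kk^\times$. If both $v$ and $v'$ have independent linear parts, then $(v')=(v)$.

\smallskip
\noindent{\bf Step 2.} (The forms $\Lambda\circ D$ span the linear forms in $v$.) One computes:
\[
\begin{array}{l|l|l}
\text{branch}&\text{move}&\Lambda(D\mathbf a)\\ \hline
i=1&\text{(I)},\ 0\le j\le\ell-2&(j+1)\,a_{1,\ell-1-j}\\
i=1&\text{(II)},\ 1\le j\le\ell-1&-b_{1,k,\ell-1-j}\\
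i=1&\text{(II)},\ j=0&b_{1k0}-b_{1,k,\ell-1}\\
i>1&\text{(III)},\ 0\le j\le d_i-1&-b_{i,k,d_i-1-j}\\
i>1&\text{(I)},\ 0\le j\le d_i-2&(j+2)\,a_{i,d_i-2-j}-(d_i-1-j)\,b_{i,1,d_i-1-j}
\end{array}
\]
The factors $j+1$ and $j+2$ lie strictly between $0$ and $\ell$. So these forms span exactly the
linear forms in $v$. From now on we use only the moves of this table.

\smallskip
\noindent{\bf Step 3.} (The linear normalization.) Take a system in which $(v,z)$ are coordinates of
$B$, while the linear parts of $\mathbf a$ are dependent. They satisfy a unique relation
$\Lambda'=a_{10}-\lambda'(v)$. The class of $a_{10}$ modulo $(v)$ is a series $h(z)\in(z)^2$.

Call $h$ \emph{non-degenerate} if its Hessian has rank $m$. For $\ell=2$ and odd $m$ require instead
that the Hessian has rank $m-1$, and that the cubic part of $h$ is non-zero on its kernel. This is an
open condition on the $3$-jet of $h$. It does not depend on the coordinates, and it holds for $\theta$.

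Compose all the moves of the table, with constant parameters $\ep_\bullet$, to get a matrix
$L(\ep_\bullet)$. By Step 2 the map $(\sigma,\ep_\bullet)\mapsto\sigma\cdot\Lambda\circ L(\ep_\bullet)$ has
surjective differential at $(1,0)$. So its image contains an open neighborhood $\mathcal U$ of
$\Lambda$, in the space of all the linear forms.

Suppose $\Lambda'\in\mathcal U$ and $h$ is non-degenerate. Applying the corresponding moves we get
$a_{10}\equiv\lambda(v)$ modulo $\cn^2$. This is the only linear relation, so the new $v$ has
independent linear parts. By Step 1 the ideal $(v)$ is unchanged, and the $3$-jet of $h$ is
multiplied by a non-zero constant. So $h$ is still non-degenerate.

\smallskip
\noindent{\bf Step 4.} (The higher order terms.) We bring this system to the model.

First we achieve $h=\theta(z)$. Unless $\ell=2$ and $m$ is odd, this is the Morse lemma. In the
remaining case the splitting lemma gives
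\[
h=z_1z_2+\dots+z_{m-2}z_{m-1}+\alpha^2z_m^2+(\text{unit})\cdot z_m^3 .
\]
Substitute $x+\alpha z_m$ for $x$ on the first branch. This preserves the ideal $(v)$ and the
linear parts of $\mathbf a$, and cancels $\alpha^2z_m^2$. Then extract the cube root of the unit.

We will use the following property of $\theta$. Any series congruent to $\theta$ modulo $(z)^j$,
$j\ge4$, equals $\theta(z')$ for some $z'\equiv z$ modulo $(z)^{j-2}$. Indeed, the partial
derivatives of $\theta$ generate an ideal containing $z_1,\dots,z_{m-1},z_m^2$, and one removes the
difference degree by degree.

Now we have, with $N=2$,
\[
\Lambda(\mathbf a)=\theta(z)+\eta,\qquad \eta\in(v)\cdot\cn^{N-1}.
\]
By Step 2 write $\eta=-\sum_D\ep_D\Lambda(D\mathbf a)$, with $\ep_D\in\cn^{N-1}$. Apply the moves with
these parameters. Then $\Lambda(\mathbf a')\equiv\theta(z)$ modulo $\cn^{N+1}$. By \eqref{Eq.mod.v} one
has $(v')=(v)$ and $a'_{10}\equiv\theta(z)$ modulo $(v)+\cn^{2N}$. So there are coordinates
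$z'\equiv z$ modulo $\cn^{2N-2}$, with $a'_{10}\equiv\theta(z')$ modulo $(v')$ and
$\theta(z')-\theta(z)\in\cn^{2N}$. Hence
\[
\Lambda(\mathbf a')-\theta(z')\in(v')\cap\cn^{N+1}=(v')\cdot\cn^N .
\]
Iterate. The transformations of the $N$'th step are trivial modulo $\cn^{N-1}$, so their product
converges. The limit system is the model.

\smallskip
\noindent{\bf Step 5.} (The passage to jets.) By \S\ref{Sec.Multigerms}.iv, a $B$-automorphism of
$R[[t]]$ and an invertible matrix take $f_*-t$ to the equations \eqref{Eq.Prenormal} of the model. For
$U\in GL_p(R)$ the multigerm $U^{-1}f_*$ is defined by $f_*-Ut$. Apply to it the same
transformation, and then Lemma \ref{Lem.Prenormal}. We get a system defining $U^{-1}f_*$, which is the
model for $U=1$. Modulo $\cn^4$ its coefficients are polynomial functions of $U$ modulo
$\cm^{N_0}$, for some $N_0$.

Take $N\ge N_0+2\tau$. The assumptions of Step 3 define an open subset
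$\Omega^\circ\subseteq\Omega_{f_*}$, by conditions on $U$ modulo $\cm^{N_0}$. It contains $1$, so it is
dense by Lemma \ref{Lem.Unstable}. Hence the $N$-jets of the multigerms $\phi(U^{-1}f_*)$, with
$\phi\in\Aut R$ and $U\in\Omega^\circ$, contain a dense open subset of $\cO^\un$.

Let $f$ have such a jet. By Lemma \ref{Lem.Determinacy} one has $f=\tilde\phi(\tilde U^{-1}f_*)$,
with $\tilde U\equiv U$ modulo $\cm^{N_0}$. Thus $\tilde U\in\Omega^\circ$. By Steps 3 and 4, $f$ is
$\cA$-equivalent to $f_*$.
\end{proof}

\begin{Remark}
The study of a map as a section of a versal family goes back to \cite{Damon}. The form $\lambda$
is modelled on the multigerms of codimension one in characteristic zero, \cite{CMW}. Those
multigerms disappear under perturbation, while $f_*$ does not. The reason is visible in Step 4: a
shift of $x$ moves $a_{10}$ by an $\ell$'th power, and the tangent space does not see this.
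\end{Remark}

\subsection{Two wild points: moduli}\label{Sec.Two.Wild}
Outside the exceptional case let $\cO=\cK g$, where $g$ consists of two wild branches. In the
exceptional case let $\cO=\cK g$, where
\[
g=\big(u,\ x^2+y^3+q(w)\big).
\]
In both cases $c(\cO)=2W$ and $\tau=2W+2$. In the first case this is \eqref{Eq.Wild}.

In the exceptional case $W=1$ and $T^1g=\kk[[x,y]]/(x^2,y^2)$. The Hessian of a germ with $b=1$ is
alternating, of even size. So it has corank two in codimension one, along the Pfaffian
hypersurface. The general residual part there is $x^2+y^3$ plus terms of higher weight. It defines
the ring $\kk[[\zeta^2,\zeta^3]]$, so the germ lies in $\cO$. Thus $c(\cO)=2$.

\begin{Proposition}\label{Prop.Wild.Moduli}
Suppose $p\ge2W$, and let $N\ge2\tau$. Then $\cO^\un\subset J^N$ is irreducible, $c(\cO^\un)\le p$,
and no $\cA$-orbit is dense in $\cO^\un$.
\end{Proposition}
\begin{proof}
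By Lemma \ref{Lem.Unstable} the set is irreducible, and $c(\cO^\un)=2W+\max(p-2W-1,0)\le p$.

\smallskip
\noindent{\bf Step 1.} (An invariant.) For $f\in\cO$ choose an element of $\cK$ taking $f$ to $g$. It
takes the image of $\kappa_f$ to a subspace of $T^1g$. This subspace is defined up to the stabilizer
of $g$. A pair with $\phi(g)=Ug$ acts on $T^1g$ as $U^{-1}\phi$.

This class of subspaces is an $\cA$-invariant of $f$. For right equivalence this is clear. A left
equivalence multiplies $f$ by a matrix that is constant modulo $(f)$, so it preserves the image of
$\kk^p$. By Lemma \ref{Lem.Determinacy}.1 the invariant depends only on the $N$-jet of $f$.

\smallskip
\noindent{\bf Step 2.} We claim: the stabilizer of $g$ preserves a subspace $T\subseteq T^1g$ with
$\dim T\ge4$, and it acts on $T$ through a group of dimension $\le\dim T-2$.

We work on one branch. Let $g_0$ be the component of $g$ following $u$. Let $E$ be the corresponding
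unit vector, and $\sigma$ the corresponding diagonal entry of $U$.
\begin{itemize}
\item {\bf A wild branch.} The ideal $J:=(u,w,x^\ell)$ is the annihilator of $T^1g$, so
$\phi(J)=J$. The module $J/J^2$ is free over $R/J$, with the basis $u,w,x^\ell$. Let
$\phi(x)\equiv\alpha x$ modulo $J+(x^2)$. Then, modulo $J^2$,
\[
g_0\equiv x^\ell,\qquad \phi(g_0)=\phi(x)^\ell+q(\phi(w))\equiv\alpha^\ell x^\ell .
\]
Compare the coefficients of $x^\ell$ in $\phi(g)=Ug$, in the row of $g_0$ and in the zero rows. This
gives $UE=\alpha^\ell E$ in $T^1g$. So the subspace $(R/J)E$, of dimension $\ell$, is preserved. The
action on it is determined by the induced automorphism of $\kk[x]/(x^\ell)$, which depends on
$\ell-1$ parameters. Let $T$ be the sum of these subspaces over the two branches.

\item {\bf The exceptional case.} Now $J:=(u,w,x^2,y^2)$ and $T:=T^1g=(R/J)E$. In $R/J$ write
$\phi(x)=\alpha x+\beta y+\eta xy$ and $\phi(y)=\alpha'x+\beta'y+\eta'xy$. Modulo $J^2$ one has
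\[
g_0\equiv x^2+y\cdot y^2,\qquad
\phi(g_0)\equiv\alpha^2x^2+\beta^2y^2+\phi(y)\big(\alpha'^2x^2+\beta'^2y^2\big).
\]
Comparing the coefficients of $x^2$ and $y^2$ gives, in $R/J$,
\[
\sigma=\alpha^2+\alpha'^2\phi(y),\qquad \sigma y=\beta^2+\beta'^2\phi(y).
\]
The second equation gives $\beta=0$, hence $\beta'\ne0$, and then $\alpha'=0$. So $\sigma=\alpha^2$,
$\eta'=0$ and $\beta'^3=\alpha^2$. Only the two parameters $\alpha,\eta$ remain.
\end{itemize}

\noindent{\bf Step 3.} By Lemma \ref{Lem.Unstable}.2, for general $U\in\Omega_g$ the image of $\kappa^U$
is a general subspace of codimension $j$ in $T^1g$. Here $j=2$ if $p=2W$, and $j=1$ otherwise. Its
intersection with $T$ is a general point of a Grassmannian of dimension
$j(\dim T-j)\ge\dim T-1$. By Step 2 the stabilizer has no dense orbit on this Grassmannian.

A dense $\cA$-orbit would be open in $\cO^\un$. It would contain $U^{-1}g$ for all $U$ in a non-empty
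open subset of $\Omega_g$. This contradicts Step 1.
\end{proof}

\section{The nice dimensions}
Let $X$ be as in \S\ref{Sec.General}.

\subsection{Stability of general maps}
\begin{Theorem}\label{Thm.Stable}
\begin{enumerate}[\bf 1.]
\item Suppose either $p<\min(M,W)$, or $\ell=2$, $p=1$ and $n$ is even. Then a general map is stable.
\item In all the other cases a general map has an unstable singularity.
\end{enumerate}
\end{Theorem}
\begin{proof}
We start with an observation that holds whenever $p<\nu$. The number $c$ is additive, and every
critical branch contributes at least $1$. So Theorem \ref{Thm.Orbits}, Lemma \ref{Lem.Occur}.1 and
Example \ref{Ex.at.most.p} give:
\begin{itemize}
\item[$(*)$] The singularities of a general map lie in finitely many $\cK$-orbits $\cO$. Each has
$c(\cO)\le p$, and $\tau-c(\cO)$ is the number of its wild branches.
\end{itemize}

{\bf 1.} Here $p<\nu$, and there are no wild branches. By Lemma \ref{Lem.Unstable} each orbit of
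$(*)$ has $c(\cO^\un)\ge p+1$. So a general map avoids $\cO^\un$.

{\bf 2.} If a multigerm is stable, then so is any subset of its branches. By Lemma \ref{Lem.Occur}.2 it
is therefore enough to find an $\cA$-invariant set of unstable germs with $c\le p$.
\begin{itemize}
\item In the exceptional case $p\ge2$. Use Proposition \ref{Prop.Wild.Moduli}.
\item Otherwise, if $p\ge W$, take the wild orbit $\cO$. By \eqref{Eq.Wild} and Lemma
\ref{Lem.Unstable} one has $c(\cO^\un)=p$.
\item The remaining case is $M\le p<W$, and then $\ell\ne2$. Take $Z$ from Lemma \ref{Lem.Moduli}.
Let $\tau_0$ be the minimum of $\tau$ on the germs in $Z$. If $\tau_0>p$, then all these germs are
unstable. Otherwise shrink $Z$ to the open set where $\tau=\tau_0$. Its orbits have $c>M$, so
$\tau_0>M$ by Lemma \ref{Lem.Determinacy}. In particular $\tau_0>\dim\coker df$, that is,
$\cm T^1f\ne0$. By Lemma \ref{Lem.Unstable} one has $c(Z^\un)=M+p-\tau_0+1\le p$. \qedhere
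\end{itemize}
\end{proof}

\begin{Example}
\begin{enumerate}[\bf i.]
\item For $\ell\ge11$ one has $W>M$ for every $r$, so the range is Mather's. For $\ell=7$ the
condition is $p<7\rho+6$.
\item For $\ell=2$ a general map is stable only if $p\ge2n$, or if $p=1$ and $n$ is even. The
unstable wild points are then singular points of the critical locus. Braune found such points for
$n\le p$, and for $p=1$ with $n$ odd, \cite[Theorem 1.1]{Braune}. They occur also when $n-p>0$ is
even and $p\ge2$, a case missing from the exceptions listed there. For $(n,p)=(4,2)$ they are cut out
on the critical curve by one Pfaffian.
\end{enumerate}
\end{Example}

\subsection{Finite lists of normal forms}
\begin{Theorem}\label{Thm.Finite}
\begin{enumerate}[\bf 1.]
\item Suppose $p<\min(M,2W)$. There is a finite list of multigerms, depending only on $n,p,\kk$, such
that every singularity of a general map is $\cA$-equivalent to a member of the list. The list
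consists of stable multigerms and of the models of Definition \ref{Def.Model}. A general map has
only finitely many unstable singularities.
\item Suppose $p\ge\min(M,2W)$. For any finite list of multigerms, a general map has a singularity that
is not $\cA$-equivalent to a member of the list. The bound $\delta_0$ does not depend on the list.
\end{enumerate}
\end{Theorem}
\begin{proof}
{\bf 1.} Take an orbit $\cO$ of $(*)$. Its stable members form at most one $\cA$-orbit, by Corollary
\ref{Cor.Stable.Unique}. If $\cO$ has no wild branch, then a general map avoids $\cO^\un$, as above.

Otherwise $\cO$ has exactly one wild branch, because $p<2W$. Each of the other branches satisfies
\[
c\le p-W<\min(W,M-W)\le3\rho+4 .
\]
For the last inequality: if $\ell\le3$, or if $\ell=5$ and $\rho=0$, then $W\le3\rho+4$. In the other
cases $M-W\le7\rho+9-W\le3\rho+4$.

By Theorem \ref{Thm.Orbits} these branches are Morin germs $A_{d_i-1}$, and $c<W$ gives $d_i<\ell$.
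Thus Theorem \ref{Thm.Wild.Normal.Form} applies. One has $c(\cO^\un)=p$, and the members of $\cO^\un$
not equivalent to the model lie in an invariant set with $c>p$. Apply Lemma \ref{Lem.Occur}.1.

{\bf 2.} If $p\ge2W$, take $Z:=\cO^\un$ from Proposition \ref{Prop.Wild.Moduli}. Otherwise
$M\le p<2W$, so $\ell\ne2$, and we take $Z$ from Lemma \ref{Lem.Moduli}. In both cases $Z$ is an
irreducible $\cA$-invariant set in a fixed jet space. It has $c(Z)\le p$ and no dense $\cA$-orbit.

Enlarge the given list by taking all the subsets of branches, in all orders. Remove from $Z$ the
closures of the orbits of those members of the list that lie in $Z$. The remaining set is dense in
$Z$. By Lemma \ref{Lem.Occur}.2 a general map has a multigerm in it.
\end{proof}

\begin{Example}
\begin{enumerate}[\bf i.]
\item For $\ell\ge7$ one has $2W>M$ for every $r$. For $\ell=5$ one has $2W=10\rho+8\ge M$, except when
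$r=0$. So in characteristic $5$ only the pair $(8,8)$ is lost.
\item (Maps of surfaces to the plane.) For $\ell\ne2,3$ we get Whitney's list: folds, transversal
double folds, and cusps. For $\ell=3$ every cusp of a general map is unstable, and is equivalent to
\[
(u,x)\mapsto\Big(u,\ \frac{x^3+ux}{1+x^2}\Big).
\]
For $\ell=2$ there is no finite list, since the double folds have moduli.
\item For $(n,p)=(2,3)$ and $\ell=2$ the model is $\big(u,\,ux,\,x^2/(1+x)\big)$. This is the pinch
point of characteristic two, cf.\ \cite{Roberts1}.
\end{enumerate}
\end{Example}

\begin{Remark}
\begin{enumerate}[\bf i.]
\item If $p>2W$, the set of Proposition \ref{Prop.Wild.Moduli} has $c=p-1$. By the proof of Lemma
\ref{Lem.Occur}, a general map then has infinitely many unstable singularities.
\item The space of coefficients is an affine space. So if $X$ is defined over an infinite subfield
of $\kk$, maps with the general properties above exist over that subfield.
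\item The assumption of large degree is used in Lemma \ref{Lem.Occur}. Unlike \cite{Mather.proj}, we
make no claim about the projections of an arbitrary embedding.
\end{enumerate}
\end{Remark}

\end{document}
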